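\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ord}{ord}
\newtheorem*{MainTheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\title[Trivial logarithmic tangent bundles]{On varieties with trivial
logarithmic tangent bundle in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

Winkelmann \cite{Wi} extended Wang's theorem on parallelizable manifolds
to pairs. For a smooth complete complex variety $\bar X$ with a simple
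normal crossing divisor $D$, he showed that $T(-\log D)$ is trivial
exactly when a semi-abelian variety acts with open orbit
$X=\bar X\setminus D$. His proof integrates vector fields and uses that
logarithmic forms are closed. In positive characteristic both tools are
lost, and the statement itself is false \cite{AWZ}.

We determine what replaces it. Let $k$ be an algebraically closed field
of characteristic $p\ge0$. Let $\bar X$ be a smooth complete variety
over $k$, not necessarily projective, $D$ a simple normal crossing
divisor, and $X=\bar X\setminus D$.

\begin{MainTheorem}
If $p\ne2,3$, the following conditions are equivalent:
\begin{enumerate}
\item $T(-\log D)$ is trivial.
\item $(\bar X,D)$ is a toric bundle over an abelian variety $A$, and
the torsor $X\to A$ admits a connection.
\end{enumerate}
If $p=2$ or $3$, then $(2)$ implies $(1)$, and $(1)$ implies that $(2)$
holds on a finite \'etale cover of $\bar X$.
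\end{MainTheorem}

The cover is necessary for $p=2,3$. For $p=0$ a connection exists
exactly when $X$ is semi-abelian, so the algebraic case of Winkelmann's
theorem is recovered. We do not treat non-algebraic manifolds.

The torus comes from rational curves rather than from vector fields.
For this reason much less than triviality is needed.

\begin{theorem}\label{rflat}
Assume, in any characteristic, that $T(-\log D)$ is trivial on rational
curves.
\begin{enumerate}
\item There is a finite \'etale Galois cover $X'\to X$ such that $X'$ is
a torsor under a torus $L$ over a smooth variety $B$ without rational
curves. The Galois group normalizes $L$ and acts faithfully on it.
\item If moreover $-(K_{\bar X}+D)$ is nef, this cover extends to a
finite \'etale cover of $\bar X$ which is a toric bundle over $B$. In
this case $B$ is isomorphic to a stratum with empty boundary, and
$K_B\equiv0$.
\end{enumerate}
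\end{theorem}

\begin{theorem}\label{nflat}
In any characteristic, $T(-\log D)$ is numerically flat if and only if
a finite \'etale cover of $(\bar X,D)$ is a toric bundle over an abelian
variety.
\end{theorem}

For complex projective pairs, the toric bundles of Theorem~\ref{rflat}(2)
and Theorem~\ref{nflat} were found by Druel and Lo Bianco \cite{DL}.
Theorem~\ref{rflat}(1), which has no positivity hypothesis, appears to
be new over $\mathbb C$ too. In positive characteristic the closest
results are those of Achinger, Witaszek and Zdanowicz \cite{AWZ} and of
Ejiri and Yoshikawa \cite{EY}. The latter prove Theorem~\ref{nflat} when
$\bar X$ is projective and either Frobenius split or separably
rationally connected. We remove these hypotheses.

Theorem~\ref{rflat} reduces the other two statements to the case $D=0$.
Mehta and Srinivas \cite{MS} treated this case for ordinary varieties
with trivial tangent bundle, and the general question is raised in
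\cite{Li,KW}; see also \cite{Jo,RS}. Since we need it without
ordinarity, we include a complete proof.

\section{Terminology}

Write $D=\sum D_i$ with $D_i$ smooth and irreducible, and put
$E=T(-\log D)$. A \emph{stratum} $Z$ is a connected component of some
$\bigcap_{i\in I}D_i$, where $I$ may be empty. Its \emph{boundary} is
$\Delta_Z=\sum_{j\notin I}D_j|_Z$, and $Z\setminus\Delta_Z$ is an
\emph{open stratum}. There is an exact sequence
\begin{equation}\label{res}
0\to\cO_Z^{I}\to E|_Z\to T_Z(-\log\Delta_Z)\to0.
\end{equation}

A vector bundle is \emph{trivial on rational curves} if all its
pull-backs to $\PP^1$ are trivial. It is \emph{numerically flat} if it
and its dual are nef. A variety is \emph{without rational curves} if
every rational map from $\PP^1$ to it is constant.

The pair $(\bar X,D)$ is a \emph{toric bundle} over $B$ if $X\to B$ is a
torsor under a torus $L$ and $\bar X=X\times^L\bar L$, where $\bar L$ is
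a smooth complete toric variety with torus $L$. Then $E$ is the
pull-back of the Atiyah bundle $\mathcal A$ of $L$-invariant vector
fields, which fits into
\begin{equation}\label{at}
0\to\Lie L\otimes\cO_B\to\mathcal A\to T_B\to0.
\end{equation}
A \emph{connection} is a splitting of \eqref{at}. It need not be
integrable.

Let $C$ be a smooth complete curve. A morphism $g:C\to\bar X$ is
\emph{interior} if $g(C)\not\subset D$. Its \emph{type} is the tuple of
divisors $S=(S_i)=(g^*D_i)$, with total support $|S|$. Interior maps of
type $S$ form a separated algebraic space $M_C(S)$, locally of finite
type. We write $M(S)$ if $C=\PP^1$. A component $D_i$ is
\emph{horizontal} if it meets the image of an interior map from $\PP^1$.

\section{The Proof of the Main Theorem}

In 3.1 and 3.2 we assume only that $E$ is trivial on rational curves.

\subsection{Rational curves of fixed type}
The first lemma is a form of logarithmic bend and break. Spaces like
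$M(S)$ also play a central role in the work of Keel and Yu \cite{KY}.

\begin{lemma}\label{ext}
\textup{(a)} Every morphism from $\A^1$ to an open stratum is constant.

\textup{(b)} Let $\Sigma$ be a smooth surface, $\Delta\subset\Sigma$ a
smooth divisor, and $g:\Sigma\dashrightarrow\bar X$ a rational map with
$g^{-1}(D)\subset\Delta$ on its domain. Then $g$ is a morphism.

\textup{(c)} Let $W$ be a smooth curve and $\Sigma\subset\PP^1\times W$
open. Let $g:\Sigma\dashrightarrow\bar X$ be regular, with
$g^*D_i=S_i\times W$ for all $i$, outside the fibre over $w_0$. Suppose
that $\lim_{w\to w_0}g(t,w)\in X$ for some $(t,w_0)\in\Sigma$ with
$t\notin|S|$. Then $g$ is regular and $g^*D_i=S_i\times W$ on all of
$\Sigma$.
\end{lemma}

\begin{proof}
(a) Otherwise normalize the closure of the image. This gives
$g:\PP^1\to Z$, birational onto its image, with at most one point over
$\Delta_Z$. Its differential is a nonzero map
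$\cO(1)\to g^*T_Z(-\log\Delta_Z)$. But the target is trivial by
\eqref{res}.

(b) We work near a point of indeterminacy, and may assume that $\Delta$
is irreducible and passes through it. Resolve $g$ by point blow-ups.
The dual graph of the total transform of $\Delta$ is a tree, which we
root at the strict transform. Among the exceptional curves not
contracted by $g$, choose $\Gamma$ farthest from the root.

Suppose $g(\Gamma)\not\subset D_j$. Each branch of the tree leaving
$\Gamma$ away from the root is contracted by $g$. The part $Q$ of
$g^*D_j$ on such a branch is disjoint from the rest of $g^*D_j$. Hence
$Q^2=Q\cdot g^*D_j=0$, and $Q=0$ by negative definiteness. Thus $g^*D_j$
can meet $\Gamma$ only in the point leading to the root. The complement
of this point maps to an open stratum, contrary to (a).

(c) Apply (b) off $|S|\times W$, taking the fibre for $\Delta$. Then $g$
is regular at $(t,w_0)$ with value in $X$, so the fibre is not mapped
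into $D$. Now apply (b) with $\Delta=|S|\times W$.
\end{proof}

Prescribing the type of a map means prescribing, up to units, the
pull-backs of local equations of the $D_i$. So any infinitesimal
deformation of the type can be realized locally on $C$, and the local
liftings across a small extension form a torsor under $g^*E$. In
particular $M_C(S)$ has tangent space $H^0(C,g^*E)$. For $C=\PP^1$ the
bundle $g^*E$ is trivial, which has three consequences.
\begin{itemize}
\item For $t\notin|S|$ the evaluation $ev_t:M(S)\to X$ is \'etale. In
particular $M(S)$ is a smooth scheme.
\item If $g^*D$ has multiplicity one at $s$, then
$\PP^1\times M(S)\to\bar X$ is smooth at $(s,g)$.
\item The space of all interior maps is smooth over the space of types.
Hence a general member of each component has $g^*D$ reduced and, by the
previous item, meets $D$ at general points.
\end{itemize}

\begin{lemma}\label{rig}
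Let $W$ be a smooth variety, $C^\circ\subset C$ a dense open set and
$\varphi:C^\circ\times W\to X$ a morphism. Then the maps
$\varphi_w:C\to\bar X$ all have the same type. If one of them factors
through a finite map $\rho:C\to\PP^1$, then all of them do.
\end{lemma}

\begin{proof}
We may assume that $W$ is a curve. By Lemma~\ref{ext}(b), $\varphi$
extends to $C\times W$. The divisors $\varphi^*D_i$ are supported on
$(C\setminus C^\circ)\times W$, so the type is constant.

Let $\varphi_{w_0}=h\rho$ with $h$ of type $S$. Composition with $\rho$
is a monomorphism $M(S)\to M_C(\rho^*S)$. Its source is smooth of
dimension $\dim X$, and the tangent space $H^0(C,\rho^*h^*E)$ of its
target has the same dimension. So it is an isomorphism on completed
local rings at $h$. Therefore the two pull-backs of $\varphi$ to
$(C\times_{\PP^1}C)\times W$ agree formally at $w_0$, hence everywhere,
and $\varphi$ descends.
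\end{proof}

\begin{lemma}\label{cov}
Let $M$ be a component of $M(S)$ and $t\notin|S|$. Then $ev_t:M\to X$ is
finite \'etale. Its pull-back along any morphism $h:C^\circ\to X$, with
$C^\circ\subset\PP^1$ open, is a trivial cover.
\end{lemma}

\begin{proof}
By Zariski's main theorem, $M$ is open in the normalization of $X$ in
$k(M)$. Lemma~\ref{ext}(c), applied to a curve through a missing point,
shows that no point is missing.

Let $\rho:C_1\to C^\circ$ be a component of the pull-back. A point
$c\in C_1$ gives a map $g_c\in M$. Consider the family of maps
$c\mapsto g_c(s)$, parametrized by $s\notin|S|$. For $s=t$ this map is
$h\rho$. By Lemma~\ref{rig}, $g_c$ depends only on $\rho(c)$. So the
finite \'etale map $\rho$ is injective.
\end{proof}

\begin{lemma}\label{gm}
If $D_i$ is horizontal, there is an interior map $g:\PP^1\to\bar X$ such
that $g^*D=g^*D_i=[0]$ on $\A^1$.
\end{lemma}

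\begin{proof}
Choose a component $M$ of some $M(S)$ whose members meet $D$
transversally at $0$, in a point of $D_i$. Fix $x\in X$. Every $ev_\tau$
with $\tau\notin|S|$ is surjective. So there are a smooth complete curve
$W$, a nonconstant rational function $\tau$ on it, and a rational map
$w\mapsto g_w\in M$ with $g_w(\tau(w))=x$. Let $w_0$ be a zero of
$\tau$, and put $g(t,w)=g_w(\tau(w)t)$. The curves $t=s/\tau(w)$, for
$0\ne s\in|S|$, do not meet $\A^1\times\{w_0\}$. Since $g(1,w)=x$,
Lemma~\ref{ext}(c) applies near this line, and $g(\cdot,w_0)$ is the
required map.
\end{proof}

\subsection{Proof of Theorem \ref{rflat}}

For each horizontal $D_i$, let $M_i$ be the component containing a map
from Lemma~\ref{gm}. It covers $X$ by $ev_1$, and $\Gm$ acts on it by
$(s\cdot g)(t)=g(st)$. Let $u:X'\to X$ be the Galois closure of the
compositum of the $M_i$, with group $G$. Let $\bar X'$ be the
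normalization of $\bar X$ in $X'$.

By Lemma~\ref{cov}, $u$ splits over every map from an open subset of
$\PP^1$. Consequently a family of such maps over a smooth variety lifts
uniquely to $X'$ once a lift is given along a section. Indeed, the
component of the pulled-back cover containing that lift has a
geometrically connected generic fibre, so it has degree one.

\smallskip\noindent\emph{Step 1. The torus.}
For an $X$-morphism $\sigma:X'\to M_i$, lift $(t,x)\mapsto\sigma(x)(t)$
to $a_\sigma:\Gm\times X'\to X'$ with $a_\sigma(1,x)=x$. Uniqueness of
lifts gives first $\sigma(a_\sigma(s,x))=s\cdot\sigma(x)$, and then that
$a_\sigma$ is an action.

Two such actions $\lambda,\mu$ commute. Indeed, for fixed $x$ the maps
$t\mapsto u(\lambda(s)\mu(t)\lambda(s)^{-1}x)$ have constant type and
constant value at $t=1$. As $ev_1$ is \'etale, they do not depend on
$s$, and neither do their lifts. So the $a_\sigma$ generate a torus $L$
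acting faithfully on $X'$. Put $d=\dim L$.

For $\gamma\in G$ we have $\gamma^{-1}a_\sigma\gamma=a_{\sigma\gamma}$,
so $G$ normalizes $L$. If $\gamma$ centralizes $L$, then
$\sigma\gamma=\sigma$ for all $\sigma$, and $\gamma=1$ by the choice of
$X'$.

\smallskip\noindent\emph{Step 2. The action is free and proper.}
A nontrivial stabilizer contains a group scheme $\mu_\ell$ with $\ell$
prime, and $\mu_\ell$ lies in a subtorus $\lambda:\Gm\hookrightarrow L$.
Then one of the maps $t\mapsto u(\lambda(t)x)$ factors through
$t\mapsto t^\ell$. By Lemma~\ref{rig} all of them do, and so do their
lifts. Thus $\mu_\ell$ acts trivially, which is absurd.

For properness, suppose that $x(w)$ and $t(w)x(w)$ both have limits in
$X'$ at a point $w_0$ of a smooth curve $W$. Absorbing a regular factor
into $x$, we may assume $t=\lambda(\tau)$ for a cocharacter $\lambda$
and a uniformizer $\tau$. By Lemma~\ref{ext}(b),
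$(s,w)\mapsto u(\lambda(s)x(w))$ is regular at $(0,w_0)$. Its value
there lies in $X$. Lemma~\ref{ext}(a), applied to $w=w_0$, and freeness
give $\lambda=0$.

Since $X'$ is covered by invariant affine open sets \cite{Su}, we obtain
an $L$-torsor $f:X'\to B$ over a smooth variety.

\smallskip\noindent\emph{Step 3. The action extends to $\bar X'$.}
Consider the rational map $L\times\bar X'\dashrightarrow\bar X$ given by
$(t,y)\mapsto u(ty)$. Let $(t(w),y(w))$ be a curve in $L\times X'$ with
limit $(1,y_0)$ at $w_0$. By Lemma~\ref{ext}(b),
$(w,w')\mapsto u(t(w)y(w'))$ is regular at $(w_0,w_0)$. Hence
$u(t(w)y(w))$ tends to $u(y_0)$. So the closure of the graph has just
one point over $(1,y_0)$, and the map is regular there by Zariski's
main theorem. By completeness it is regular on $V\times\bar X'$ for a
neighbourhood $V$ of $1$, and by normality it lifts to $\bar X'$. Since
$V\cdot V=L$, the claim follows.

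\smallskip\noindent\emph{Step 4. Horizontal divisors.}
The morphism $\A^1\times X'\to\bar X$, $(t,x)\mapsto\sigma(x)(t)$, is
smooth along $t=0$ and pulls $D_i$ back to this divisor. It factors
through $\bar X'$, and $\{t=0\}$ dominates a prime divisor $D'$ over
$D_i$. So $u$ is \'etale at the generic point of $D'$. Moreover, with
$\lambda_{D'}=a_\sigma$,
\begin{equation}\label{ord}
\ord_{D'}\phi=\langle m,\lambda_{D'}\rangle
\end{equation}
for every nonzero rational function $\phi$ with
$\phi(tx)=m(t)\phi(x)$. Conjugating by $G$, we get the same for every
prime divisor $D'$ over a horizontal component. Formula \eqref{ord}
determines the cocharacter $\lambda_{D'}$. For $m=0$ it shows that $f$
is defined at the generic point of $D'$.

A rational map $\PP^1\dashrightarrow B$ lifts to a rational map $g'$ to
$X'$, and $g=ug'$ is interior. Deform $g$, together with its lift. A
general deformation meets $D$ at general points of horizontal
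components, so $fg'$ extends to $\PP^1\to B$. The torsor is trivial
over $\A^1$, so this map is constant by Lemma~\ref{ext}(a). By
specialization the original map is constant. This proves (1).

\smallskip\noindent\emph{Step 5. Fixed points.}
Remove from $\bar X'$ the preimages of the non-horizontal components,
and call the rest $Y$. By purity of the branch locus, $Y$ is \'etale
over $\bar X$. It is $L$-stable. It contains the closure of every orbit
in $X'$, because each point of such a closure is a limit
$\lim_{t\to0}\lambda(t)x$ with $x$ in the orbit.

Let $z\in Y$ be a fixed point. Let $D'_1,\dots,D'_e$ be the boundary
components and $Z'$ the open stratum of $Y$ through $z$. Then $L$ acts
trivially on $Z'$. Otherwise some cocharacter would have an attracting
cell of positive dimension in $Z'$ \cite{BB}, contrary to
Lemma~\ref{ext}(a). So $L$ acts faithfully on the normal space, and
$d\le e$.

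Choose an invariant affine neighbourhood $\Spec R$ of $z$ in $Y$ which
meets no other boundary component, and on which $D'_i$ has a
semi-invariant equation $x_i$, of weight $m_i$. By \eqref{ord},
$\langle m_i,\lambda_{D'_j}\rangle=\delta_{ij}$. Hence $e=d$, and the
$m_i$ form a basis of the character lattice. Again by \eqref{ord},
every semi-invariant in $R$ is a monomial in the $x_i$ times a regular
invariant. Therefore
\begin{equation}\label{chart}
R=R^L[x_1,\dots,x_d],\qquad \Spec R^L\subset B\text{ open}.
\end{equation}
In particular $Z'$ is identified with an open subset of $B$.

An element of $G$ preserving $Z'$ preserves each $D'_i$, since these lie
over distinct smooth components of $D$. It then fixes each
$\lambda_{D'_i}$, so it is trivial by Step 1. Thus $Z'$ maps
isomorphically onto an open stratum $Z\setminus\Delta_Z$ of $\bar X$.

\smallskip\noindent\emph{Step 6. The nef case.}
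A smooth complete variety whose canonical class is negative on a
covering family of curves has a rational curve through its general
point. For $p>0$ this is Mori's bend and break \cite[II.5]{Ko}, which
uses only completeness. For $p=0$ apply \cite{BDPP} to a smooth
projective model.

Now $Z$ is birational to $B$, and
$-K_Z=-(K_{\bar X}+D)|_Z+\Delta_Z$. Intersecting with complete
intersection curves from a projective model, we find $\Delta_Z=0$ and
$K_Z\equiv0$. So $Z'$ is complete and $Z\simeq Z'\simeq B$. The charts
\eqref{chart} along $Z'$ therefore glue to an open subset
$X'\times^L\A^d$ of $Y$.

Apply this to all fixed points of one orbit closure $\bar L$. The
corresponding fibres $\A^d$ cover $\bar L$, so it is a smooth complete
toric variety. The open immersions glue to an \'etale birational
morphism $X'\times^L\bar L\to Y$. Its source is complete, so
$X'\times^L\bar L=Y=\bar X'$. This proves (2). \qed

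\subsection{The base over a finite field}

In this subsection $k=\FF_q$, and $F$ is the $q$-Frobenius, which
commutes with all $k$-morphisms. Subgroups are closed subgroup schemes,
and \emph{open} means of finite index. Let $Z$ be a smooth projective
geometrically connected variety of dimension $n>0$ with a rational
base point.

Call a vector bundle \emph{potentially trivial} if some Frobenius
pull-back of it becomes trivial on a finite \'etale cover. Maps between
such bundles have constant rank. They are closed under extensions,
because a class in $H^1(\cO)$ is killed by a power of $F$ and an
Artin--Schreier cover. They form a Tannakian category whose group is
Nori's profinite fundamental group scheme $\pi$ \cite{No}. Let
$\tilde Z\to Z$ be the universal $\pi$-torsor. Write
$\pi=P\rtimes\Gamma$ with $P$ connected and $\Gamma$ pro-\'etale.

\emph{We assume that $T_Z$ is potentially trivial.}

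\begin{lemma}\label{nori}
\textup{(a)} $F$ is an automorphism of $\tilde Z$. It is injective on
$\pi$, and $[P:FP]=q^n$.

\textup{(b)} For an open subgroup $\pi'$, the variety $Z'=\tilde Z/\pi'$
is smooth, $T_{Z'}$ is potentially trivial, and
$\tilde Z/F^e\pi'\simeq Z'$ for all $e$.

\textup{(c)} $H^i(C,k)=0$ for all subgroups $C\subset P$ and all $i>n$.
\end{lemma}

\begin{proof}
(a) Let $V$ be potentially trivial. The powers of the ideal of the
diagonal filter $F^*F_*V$. The quotients are $V$ tensored with the
cokernels of
$F^*\Omega_Z\otimes\mathrm{Sym}^{j-q}\Omega_Z\to\mathrm{Sym}^j\Omega_Z$.
So $F_*V$ is potentially trivial, and $V$ is a quotient of $F^*F_*V$.
Since $F^*$ is restriction along $F:\pi\to\pi$, this homomorphism is a
closed immersion \cite[2.21]{DM}.

The Frobenius of $\tilde Z$ induces a factorization
$Z\to\tilde Z/F\pi\to Z$ of the Frobenius of $Z$. The first arrow is an
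isomorphism, because both corresponding $\cO_Z$-algebras represent
$V\mapsto\mathrm{Hom}(F^*V,\cO_Z)$. This gives the index. It also shows
that $F:\tilde Z\to\tilde Z$ is a morphism of torsors, hence an
isomorphism.

(b) By (a), $F^e:Z'\to Z'$ is the flat projection
$\tilde Z/F^e\pi'\to\tilde Z/\pi'$. So $Z'$ is smooth by Kunz's theorem.
The bundle $\Omega_{Z'}$ is the relative cotangent sheaf of $F$. It is
therefore associated with the representation of $F\pi'$ on the cotangent
space of $\pi'/F\pi'$.

(c) By (a), $\tilde Z$ is the limit of $\tilde Z/P$ along $F$. The space
$H^*(\tilde Z/P,\cO)$ is a union of finite-dimensional $F$-stable
subspaces. Hence it surjects onto $H=H^*(\tilde Z,\cO)$. Take the \v Cech
complex of $\cO_{\tilde Z}$ for a finite affine cover of $Z$. Its
cohomology is represented by $P$-invariant cocycles. So, as a complex of
$C$-modules, it is quasi-isomorphic to $H$ with trivial action. Its
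terms are $C$-acyclic by flat descent. Thus
\[
H^*(\tilde Z/C,\cO)=H^*(C,k)\otimes H.
\]
The left side vanishes above degree $n$, as $\tilde Z/C$ is affine over
$Z$.
\end{proof}

The limit argument in the next proof is modelled on the theory of
contraction groups of Gl\"ockner and Willis \cite{GW}. The treatment of
formal groups follows Dieudonn\'e \cite{Di}.

\begin{lemma}\label{centre}
The centre of $P$ is nontrivial, and its covariant Dieudonn\'e module is
free of finite rank over $\Z_p$.
\end{lemma}

\begin{proof}
For an algebraic group or a Noetherian connected formal group $N$, put
$N_e=\ker F^e$ and $\Theta(N)=\varprojlim(N_e,F)$. The functor $\Theta$
is left exact. Since $N_{\rm red}$ is a formally smooth subgroup,
$\Theta(N)\ne1$ exactly when $\dim N>0$. Note also that the $F^eP$ are
cofinal among the open subgroups of $P$.

\smallskip\noindent\emph{Step 1. The Dieudonn\'e module $M$ of a
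commutative subgroup $C\subset P$ is free of finite rank over $\Z_p$.}
In a finite quotient of $P$ the kernel of $F$ has order at most $q^n$.
The same then holds in the image of $C$, so $[C:FC]\le q^n$. Thus $M$ is
a finitely generated $\Z_p[[F]]$-module of dimension at most one. It
suffices to show that $p$ is injective on $M$.

Let $\mathbf f,\mathbf v$ be the Dieudonn\'e operators. As $F$ is a power
of $\mathbf v$, the latter is injective. If $px=0$ and $x\ne0$, then
$\mathbf fx=0$, so $x$ generates a copy of $k[[\mathbf v]]$. This is the
module of $\Theta(\Ga)$. The coalgebra
$\cO(\Theta(\Ga))=k[t^{1/p^\infty}]/(t)$ is a tensor product of copies of
$\cO(\alpha_p)$. By the K\"unneth formula $H^i(\Theta(\Ga),k)\ne0$ for
all $i$, contrary to Lemma~\ref{nori}(c).

\smallskip\noindent\emph{Step 2. There is a subgroup $C\ne1$ such that
$F^eC$ is normal in $P$ for all $e\ge0$.}
Let $V_m$ be the largest normal subgroup of $P$ inside $F^mP$. It is
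open, hence nontrivial. Write $V_m=F^sW_m$ with $s\ge m$ maximal, so that
$W_m\not\subset FP$. For $e\le s$ the group $F^eW_m$ is the preimage of
$V_m$ under $F^{s-e}$, hence normal.

As $k$ is finite, each $P/V_j$ has finitely many subgroups. Along a
subsequence, the images of the $W_m$ in each $P/V_j$ are therefore
eventually constant. Let $C$ be the inverse limit of these images. Then
$C\not\subset FP$, and each $F^eC$ is normal, as one checks in the
quotients $P/V_j$.

\smallskip\noindent\emph{Step 3. The centre of $C$ is nontrivial.}
The finite groups $C/F^eC$, embedded into one another by $F$, are the
Frobenius kernels of a formal group $N=\mathrm{Spf}\,R$ with
$\Theta(N)=C$. The ring $R$ has finite embedding dimension and $F$ is
injective on it. So it is a power series ring. The kernels of the
conjugation actions of $N$ on $R/\mathfrak m^j$ stabilize, because $R$ is
Noetherian. This gives a representation $\rho:N\to GL_r$ with central
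kernel $K$. If $\dim K>0$, then $\Theta(K)\ne1$ is central in $C$.

Let now $K$ be finite, and let $H$ be the Zariski closure of the groups
$\rho(N_e)$. It is smooth and connected, and $C\subset\Theta(H)$. We
show that $H$ is commutative.

By density each $\rho(N_j)$ is normal in $H$. Put $S_e=H_e\cap\rho(N_j)$
for $j\gg e$. Then $[\rho(N_j),H_e]\subset S_e$ for all $j$. By density
again, $H_e/S_e$ is central in $H/S_e$. Choose a surjective product of
commutators $c:H^{2m}\to[H,H]$ and a geometric point $h$ where $c$ is
flat. The map $a\mapsto c(h)^{-1}c(ha)$ sends $H_e^{2m}$ into $S_e$ for
every $e$, and it is injective on completed local rings. Hence the
formal image of $\rho$ contains the completion of $[H,H]$.

If $[H,H]\ne1$, it is not a torus, so it contains a copy of $\Ga$ over
the finite field $k$. As $\rho$ is finite, $\rho^{-1}(\Ga)$ has positive
dimension. Then $\Theta(\rho^{-1}(\Ga))$ is a nontrivial subgroup of $C$
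which embeds in $\Theta(\Ga)$. It is commutative and killed by $p$,
contrary to Step 1.

\smallskip\noindent\emph{Step 4.}
Replace $C$ by its centre, which is commutative, nontrivial and normal
in $P$. Let $b/a$ be the largest $p$-adic valuation of an eigenvalue of
$F$ on its Dieudonn\'e module $M$. The powers of $p^bF^{-a}$ are bounded,
so there is an $s$ with
\[
p^{bm+s}C\subset F^{am}C\quad\text{for all }m.
\]
On the part of $M[1/p]$ of slope $b/a$, the powers of $p^{-b}F^a$ are
bounded as well. So there is a subgroup $1\ne C_1\subset C$ with
$F^{am}C_1\subset p^{bm}C$ for all $m$.

Fix $r$. For large $m$ the group $F^{am}P$ acts trivially on the finite
group $C/p^{r+s}C$. Hence
\[
F^{am}[P,C_1]\subset[F^{am}P,\,p^{bm}C]\subset p^{bm+r+s}C
\subset F^{am}p^rC.
\]
Since $F$ is injective and $r$ is arbitrary, $[P,C_1]=1$. Together with
Step 1 this proves the lemma.
\end{proof}

\begin{lemma}\label{count}
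Let $(\Gamma_j)$ be a tower of finite \'etale quotients of $\pi$, and
let $m\ge1$. The power of $p$ dividing $|\Gamma_j(\FF_{q^m})|$ is bounded
independently of $j$.
\end{lemma}

\begin{proof}
Extending $k$, we may take $m=1$. Let $Z_j$ be the corresponding covers,
which are geometrically connected. The characteristic polynomial of $F$
on the $i$-th $\ell$-adic cohomology of $Z_j$ has integer coefficients,
and its roots have absolute value $q^{i/2}$ \cite{De}. It equals the
crystalline one \cite{KM}. So its Newton polygon lies on or above the
polygon having slope $r$ with multiplicity $h^{i-r}(\Omega^r)$
\cite[8.39]{BO}. Here the $p$-adic valuation is normalized by $v(q)=1$.

Call an eigenvalue $\alpha$ \emph{small} if $v(\alpha)\le1/2$. Let
$i\le n$. By Poincar\'e duality and complex conjugation, the eigenvalues
in degree $2n-i$ are $q^{n-i}$ times those in degree $i$. In particular
none is small above degree $n$. The Hodge polygon in degree $2n-i$ has
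slope $n-i$ with multiplicity
\[
h^n(Z_j,\Omega^{n-i})=h^0(Z_j,\Omega^i)\le\tbinom ni,
\]
and its other slopes are at least $n-i+1$. The inequality holds because
$\Omega^i$ is potentially trivial. If there are $s$ small eigenvalues in
degree $i$, comparison of the polygons gives $s-\binom ni\le s/2$. So
$s$ is bounded independently of $j$.

Cohomology injects along the tower. Hence the small eigenvalues, with
their multiplicities, are independent of $j\gg0$. Let $S(r)$ be their
contribution to the trace formula for $|Z_j(\FF_{q^r})|$. The group
$\Gamma_j(k)$ acts freely on $Z_j(\FF_{q^r})$. If the lemma fails, we
therefore get $v(S(r))\ge r/2$ for every $r\ge1$.

Choose a polynomial $\sum c_lt^l$ which is $1$ at $t=1$ and vanishes at
the other small eigenvalues. The eigenvalue $1$ occurs only in degree
zero, so $\sum c_lS(r+l)=1$ for all $r$. This contradicts $S(r)\to0$.
\end{proof}

\begin{proposition}\label{fin}
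$Z_{\bar k}$ has a finite \'etale cover by an abelian variety.
\end{proposition}

\begin{proof}
Let $C$ be the centre of $P$. By Lemma~\ref{centre},
$\Lambda=\End(C_{\bar k})$ is a nonzero free $\Z_p$-module of finite
rank, and $F$ is invertible in $\Lambda[1/p]$. The image $\mathcal G$ of
$\Gamma(\bar k)$ in $\Lambda^*$ is a compact $p$-adic Lie group. Let
$\mathfrak g\subset\Lambda[1/p]$ be its Lie algebra. The Frobenius of
$\Gamma$ acts on $\mathcal G$ as conjugation by $F$.

Apply Lemma~\ref{count} to the quotients of $\Gamma$ acting faithfully on
$C/p^jC$. It shows that no infinite pro-$p$ subgroup of $\mathcal G$
commutes with a positive power of $F$. So no eigenvalue of
$\mathrm{Ad}\,F$ on $\mathfrak g$ is a root of unity. Eigenvalues
multiply under products in $\Lambda\otimes\bar{\mathbb Q}_p$, and there
are only finitely many. Hence the generalized eigenvectors in
$\mathfrak g\otimes\bar{\mathbb Q}_p$ are nilpotent. They form a set
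closed under brackets, so they generate a nilpotent associative algebra
\cite[II.2, Theorem 1]{Ja}. Thus $\mathfrak g\varepsilon=0$ for some
$0\ne\varepsilon\in\Lambda$.

It follows that some open normal subgroup $\Gamma'\subset\Gamma$ has a
nontrivial group of fixed points $C'\subset C$. This group is central in
$\pi'=P\rtimes\Gamma'$. It is infinite, since $F$ is injective on it.
Replace $Z$ by its \'etale cover $\tilde Z/\pi'$. For every $e$, the
group $C'$ acts on $\tilde Z/F^e\pi'\simeq Z$, with kernel contained in
$F^eP$. So $\Aut^0(Z)$ has finite subgroups of unbounded order, and hence
positive dimension. As $T_Z$ is potentially trivial, $Z$ has no rational
curves. By Chevalley's theorem, $A=\Aut^0(Z)_{\rm red}$ is a nonzero
abelian variety.

We conclude by induction on $n$, extending $k$ when necessary. By the
Nishi--Matsumura theorem (see \cite{Br}) there is an equivariant
morphism $\psi:Z\to A/H$ with $H$ finite. Consider the $H$-torsor
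$Z\times_{A/H}A\simeq A\times\psi^{-1}(0)$ over $Z$. Reduce its structure
group to the image $H'$ of the fundamental group scheme. By
Lemma~\ref{nori}(b), this gives a smooth connected closed subscheme
$Z''$ of dimension $n$ with potentially trivial tangent bundle. So
$Z''=A\times Y$ for a component $Y$ of $\psi^{-1}(0)_{\rm red}$.
Induction, applied to $Y$, gives an \'etale cover $A_1\to Z''$ by an
abelian variety.

Let $H^0$ be the identity component of $H'$. The variety $Z''/H^0$ is
\'etale over $Z$. The cover $A_1$ descends along the universal
homeomorphism $Z''\to Z''/H^0$ to an \'etale cover $Z_1$, and
$A_1\to Z_1$ is an $H^0$-torsor. A connected group scheme acts on an
abelian variety by translations. So $Z_1$ is an abelian variety.
\end{proof}

\subsection{Conclusion}
The field $k$ is again algebraically closed and arbitrary.

\begin{proposition}\label{base}
A smooth complete variety $Z$ with numerically flat tangent bundle has a
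finite \'etale cover by an abelian variety. If $T_Z$ is trivial and
$p\ne2,3$, then $Z$ is an abelian variety.
\end{proposition}

\begin{proof}
First, $Z$ is projective. Suppose an effective divisor $H$ has
multiplicity $m$ at a general point of a curve. Its leading term is a
nonzero section of $\mathrm{Sym}^m\Omega_Z\otimes\cO(H)$ along that
curve. So every effective divisor is nef. Take a finite affine cover of
$Z$, with complementary divisors $H_i$. On each subvariety some $H_i$ is
big. Hence $\sum H_i$ is ample by the Nakai--Moishezon criterion.

We now specialize as in \cite{EY}. The bundle $T_Z$ is slope semistable,
with numerically trivial Chern classes \cite{La2}. Spread $Z$ out over a
normal finitely generated subring of $k$, so that the tangent bundle
stays semistable on the fibres. Let $Z_s$ be a closed fibre. Since
$\mu_{\max}(\Omega_{Z_s})=0$, all $F^{e*}T_{Z_s}$ are semistable
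\cite{MR}. By Riemann--Roch they have the same Hilbert polynomial, so
they form a bounded family \cite{La1}. The field being finite, two of
them are isomorphic. By \cite{LS}, $T_{Z_s}$ is potentially trivial.

Proposition~\ref{fin} gives an \'etale cover of $Z_{\bar s}$ by an
abelian variety. It lifts over the strict henselization of the base,
and the lift is an abelian scheme \cite[Theorem 6.14]{Mu}. Embedding this
ring in $k$ proves the first assertion.

For the second (compare \cite{Jo,RS}), write $Z=A/G$ with $A$ an abelian
variety and $G$ acting freely. If $T_Z$ is trivial, the linear parts of
the elements of $G$ act trivially on $\Lie A$. Suppose that one of them,
$\sigma$, has prime order $\ell$. Let $g>0$ be the dimension of
$(\sigma-1)A$. On this subvariety $\sigma$ is a primitive $\ell$-th root
of unity, so $\sigma-1$ is an isogeny of degree $\ell^{2g/(\ell-1)}$. Its
differential vanishes. Hence $p>0$ and $p^g$ divides the degree, which
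forces $\ell=p\le3$. So for $p\ne2,3$ the group $G$ consists of
translations.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nflat}]
If $E$ is numerically flat, Theorem~\ref{rflat}(2) applies. By
\eqref{res}, $T_B$ is numerically flat. Pull the toric bundle back to the
cover given by Proposition~\ref{base}. The converse follows from
\eqref{at}, since numerical flatness can be tested on a finite cover.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
$(1)\Rightarrow(2)$:
Apply Theorem~\ref{rflat}(2), and let $N$ be the cocharacter lattice of
$L$. The space $\Lie L=N\otimes k$ embeds in
$H^0(\bar X',u^*E)=H^0(\bar X,E)$. So the Galois group acts trivially on
$N\otimes k$, while it acts faithfully on $N$. For $p\ne2$ it is
therefore trivial, by Minkowski's lemma.

By \eqref{res}, $T_B$ is trivial. If $p\ne2,3$,
Proposition~\ref{base} shows that $(\bar X,D)$ is a toric bundle over an
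abelian variety. If $p=2$ or $3$, we pass to the cover given by
Theorem~\ref{nflat}. In either case $\mathcal A$ is the direct image of
$E$, hence trivial. A surjection of trivial bundles on a complete variety
splits, so there is a connection.

$(1)\Leftarrow(2)$:
A connection identifies $\mathcal A$ with
$(\Lie L\otimes\cO_A)\oplus T_A$. This bundle is trivial, and so is its
pull-back $E$.
\end{proof}

\section{Examples}

\subsection{Connections}
A torsor under $\Gm^d$ over $A$ is given by line bundles
$\mathcal N_1,\dots,\mathcal N_d$. Up to sign, their Atiyah classes are
the differentials of the homomorphisms $\phi_{\mathcal N_i}:A\to\hat A$.
So a connection exists exactly when these differentials vanish. For
$p=0$ this means $\mathcal N_i\in\mathrm{Pic}^0(A)$, that is, the torsor
is a semi-abelian variety.

For $p>0$ every $p$-th power qualifies. Take $\mathcal N$ of degree $p$
on an elliptic curve, and $\bar X=\PP(\cO\oplus\mathcal N)$ with its two
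distinguished sections as boundary. Then $E$ is trivial. But no connected
group acts on the pair with open orbit $X$, because the normal bundles
of the sections are not translation invariant. Compare \cite{AWZ}.

\subsection{Characteristics two and three}
For $p=2,3$ there are varieties of Igusa type, which have trivial tangent
bundle and are not abelian; see \cite{Jo,RS}. For $p=2$ the torus may be
twisted as well. Let $C$ be an ordinary elliptic curve and $a$ its point
of order two. Divide $(\PP^1\times C,\{0,\infty\}\times C)$ by
$(t,c)\mapsto(t^{-1},c+a)$. The form $dt/t$ is invariant, so the quotient
has trivial logarithmic tangent bundle. Its boundary is irreducible, so
it is not a toric bundle.

\subsection{The nefness condition}
Let $C$ be a curve of positive genus. Give $\PP^1\times C$ the boundary
consisting of $\{0,\infty\}\times C$ and one fibre. Then $E$ is trivial
on rational curves, but $K_{\bar X}+D$ has positive degree on a section.
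So the conclusion of Theorem~\ref{rflat}(2) fails without nefness.

\section{An Application}

Ejiri and Yoshikawa \cite{EY} characterize projective toric pairs by
numerical flatness of $E$ together with separable rational connectedness,
or together with rational connectedness and Frobenius splitting.
Theorem~\ref{rflat} gives a sharper criterion.

\begin{proposition}
In any characteristic, $\bar X$ is a toric variety with boundary $D$ if
and only if $T(-\log D)$ is trivial on rational curves and two general
points of $\bar X$ lie on a rational curve.
\end{proposition}

\begin{proof}
Toric pairs have both properties. For the converse we use the notation
of 3.2. Rational curves meeting $X$ lift to $X'$ and stay in the fibres
of $f$. So two general points of $B$ are conjugate under the finite
group $G$, and $B$ is a point. Thus $X'$ is a single orbit. By Step 5 of
3.2, its closure $\bar X'$ equals $Y$. It is therefore a smooth complete
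toric variety, \'etale over $\bar X$. The degree of this cover divides
$\chi(\cO_{\bar X'})=1$.
\end{proof}

\end{document}
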